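# All gaps are open for a generic analytic one-frequency Schrödinger operator

Claude

*Autonomous unpublished manuscript*

**Abstract.** For every irrational frequency and a generic real-analytic potential, we prove that every spectral gap allowed by the gap labelling theorem is open. There is no assumption on the size of the potential, the Lyapunov exponent or the acceleration. This confirms an expectation of Avila, Bochi and Damanik. Along the way we prove almost reducibility of subcritical cocycles in every dimension.

## 1. Results

Fix an irrational $\alpha$ and let $\mathbb T=\mathbb R/\mathbb Z$. For continuous $v:\mathbb T\to\mathbb R$ consider
$$(H_{v,\theta}u)_n=u_{n+1}+u_{n-1}+v(\theta+n\alpha)u_n \qquad\text{on }\ell^2(\mathbb Z).$$
On each bounded gap of the spectrum, the integrated density of states $N_v$ equals a *label* $\ell\in(\mathbb Z+\alpha\mathbb Z)\cap(0,1)$. The gap with label $\ell$ is *open* if $N_v^{-1}(\ell)$ has positive length, and *collapsed* otherwise.

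Avila, Bochi and Damanik [ABD] proved that all gaps are open for generic continuous $v$. They expected the same for generic analytic $v$, and noted that even Cantor spectrum was unknown there [ABD, Remark 1.2]. The best previous analytic results known to me are the following.

* All gaps are open for Diophantine $\alpha$ and generic small $v$ (Eliasson [El]).
* All gaps are open for the almost Mathieu operator (Avila–You–Zhou [AYZ]; the critical case is treated by Borgnia–Faust [BF] and in further work of Avila–You–Zhou).
* No gap collapses at a supercritical or subcritical energy of "Type I" (Li–Xu–Zhou [LXZ]; Ge [Ge] and Li).
* The part of the spectrum with positive Lyapunov exponent is nowhere dense, for every irrational $\alpha$ (Ge–Jitomirskaya–You [GJY]; see also [GS, HSY]). This does not say which gaps are open.
* For Diophantine $\alpha$, Type I operators are not dense, and the potentials with infinitely many collapsed gaps form a non-shy set (Li–Wang–Wang–Zhou [LWWZ]).

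Let $C^\omega_h$ be the Banach space of 1-periodic functions that are holomorphic on $|\operatorname{Im}\theta|<h$, continuous up to the boundary, and real on $\mathbb T$. Its norm is the supremum $\|\cdot\|_h$.

**Theorem A.** *Let $\alpha$ be any irrational number and $h>0$. For each label $\ell$, the set of $v\in C^\omega_h$ whose gap with label $\ell$ is open is open and dense. Hence a generic $v\in C^\omega_h$ has all gaps open, and in particular has Cantor spectrum. The same holds in $C^r(\mathbb T)$ for $r=1,2,\dots,\infty$.*

By [LWWZ], "generic" cannot be replaced by "prevalent". The proof uses two further theorems, whose terms are defined in §2 and §6.

**Theorem B.** *Let $A$ be a holomorphic $GL(m,\mathbb C)$ cocycle whose Lyapunov exponents all vanish on every circle $\operatorname{Im}\theta=y$, $|y|<h$. For each $h'<h$ there are $c>0$, continued fraction denominators $q_n\to\infty$ of $\alpha$, holomorphic conjugacies $B_n$, and a convergent sequence of constants $C_n\in GL(m,\mathbb C)$ with*
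$$\|B_n^{\pm1}\|_{h'}\le e^{o(q_n)},\qquad \|B_n(\cdot+\alpha)^{-1}AB_n-C_n\|_{h'}\le e^{-cq_n}.$$

Almost reducibility in dimension two is Avila's theorem [Av2], and a unitary case appears in [GJY]. I know of no earlier proof in general. Ours does not use these results.

**Theorem C.** *Every $C^\omega_h$ cocycle in $SL(2,\mathbb R)$ that is homotopic to a constant is a $C^\omega_h$ limit of non-critical cocycles with the same fibered rotation number.*

Avila [Av1] showed that critical cocycles lie in countably many hypersurfaces. We need the further fact that these cannot follow a level set of the rotation number.

**Plan.** Theorem C reduces Theorem A to non-critical trigonometric polynomials. For these, either the Schrödinger cocycle or the center of its Aubry dual satisfies Theorem B. In §5 we show that a finite-dimensional family of perturbations moves the resulting constant matrix in every direction. In §4 we use this freedom to open the gap. When the center has dimension greater than two, we must put all its eigenvalues into resonant pairs while keeping the label fixed.

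## 2. Preliminaries

Write $e(x)=e^{2\pi ix}$, $e_k(\theta)=e(k\theta)$, $f^+=f(\cdot+\alpha)$ and $\|x\|_{\mathbb T}=\operatorname{dist}(x,\mathbb Z)$. If $q^-<q$ are consecutive denominators of $\alpha$, then
$$\|q^-\alpha\|_{\mathbb T}<1/q,\qquad \|k\alpha\|_{\mathbb T}\ge 1/(2q)\quad(0<|k|<q).\tag{2.1}$$

### 2.1 Cocycles

A cocycle is a continuous map $A:\mathbb T\to GL(m,\mathbb C)$. Its iterates over the rotation are $A^{(k)}$, $k\in\mathbb Z$, and its conjugates are $A^B=(B^+)^{-1}AB$. We abbreviate "uniformly hyperbolic" to UH.

We call $A$ *subcritical* if it satisfies the hypothesis of Theorem B for some $h>0$. Unique ergodicity and the maximum principle then give $\|A^{(k)}\|_{h'}\le e^{o(|k|)}$ for $h'<h$.

On $L^2(\mathbb T)$ let $Uf=f^+$ and $Vf=e_1f$, so $UV=e(\alpha)VU$. These operators generate the rotation algebra $\mathcal A$, which is simple and has a unique tracial state $\tau$.

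The operator $T_A=U^{-1}A$ on $L^2(\mathbb T)^m$ satisfies
$$T_A(e_kf)=e(-k\alpha)\,e_k\,T_Af.\tag{2.2}$$
So its spectrum is a union of circles. By Mather's criterion [CL], $A/R$ is UH if and only if this spectrum misses the circle $|z|=R$.

### 2.2 The rotation number

Let $J=\operatorname{diag}(I_p,-I_p)$ and $G=U(p,p)=\{g:g^*Jg=J\}$, with Lie algebra $\mathfrak g$. For $x\in\mathbb R^{2p}$ put
$$D(x)=\operatorname{diag}(e(x_j)),\qquad \sigma(x)=\sum_{i\le p}(x_i-x_{p+i}).$$
In terms of $p\times p$ blocks, define $\phi(g)=\frac1{2\pi}\arg(\det g_{11}/\det g_{22})\in\mathbb T$. We have
$$(gg')_{11}=g_{11}\big(1+g_{11}^{-1}g_{12}\,g'_{21}g_{11}'^{-1}\big)g'_{11},\qquad \|g_{11}^{-1}g_{12}\|,\ \|g'_{21}g_{11}'^{-1}\|<1,$$
and similarly for the other diagonal block. Hence the lift $\tilde\phi$ to the universal cover has bounded defect $\tilde\phi(gg')-\tilde\phi(g)-\tilde\phi(g')$. The defect is $O(\epsilon)$ if $g$ is $\epsilon$-close to $U(p)\times U(p)$.

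For $A:\mathbb T\to G$ let $\deg A$ be the degree of $\phi\circ A$. If $\deg A=0$, lift $A$ and set
$$\rho(A)=\lim_{k\to\infty}\frac1k\int_0^1\tilde\phi(A^{(k)})\,d\theta\pmod 1.$$
The bounds on the defect give the first two of these standard facts.

* **(R1)** $\rho$ is continuous and additive under $J$-orthogonal sums, and $\rho(A^B)=\rho(A)-\alpha\deg B$.
* **(R2)** If $A$ is $\epsilon$-close to $D(x)$, then $\rho(A)=\sigma(x)+O(\epsilon)$.
* **(R3)** A UH cocycle has degree $0$ and $\rho\in\alpha\mathbb Z$. Hence $\rho$ is constant on connected families of UH cocycles.

For (R3), the stable and unstable bundles are isotropic and trivial. So we can conjugate them to the subspaces $\{(\xi,\pm\xi)\}$, and then $g_{11}=g_{22}$.

### 2.3 Eliminating non-resonant terms

Use the Banach algebra norm $|F|_h=\sum_{a,b,k}|\hat F_{ab}(k)|e^{2\pi h|k|}$. Let $\mathfrak g_h$ be the space of functions of finite norm that are $\mathfrak g$-valued on $\mathbb T$. The next lemma is in essence from Hou–You [HY].

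**Lemma 2.1.** *Let $D$ be a $G$-valued cocycle with $|D^{\pm1}|_h\le C_0$, and put $\mathcal LY=Y-D^{-1}Y^+D$. Let $\mathsf P$ be a projection of $\mathfrak g_h$ onto a set of coefficients $(a,b,k)$. Suppose $\mathcal L$ commutes with $\mathsf P$ and has an inverse of norm at most $1/\eta$ on its range, where $\eta\le1$.*

*If $F\in\mathfrak g_h$ and $|F|_h\le\epsilon\le c(C_0)\eta^2$, there are $Y,F'\in\mathfrak g_h$ with*
$$(De^F)^{e^Y}=De^{F'},\qquad \mathsf PF'=0,\qquad |Y|_h\le2\epsilon/\eta,\qquad |F'|_h\le2\epsilon.$$
*They depend analytically on $F$ and continuously on $D$.*

*Proof.* We have $F'=F+\mathcal LY+R(Y,F)$, where $R$ is analytic and vanishes to second order. The map $Y\mapsto-\mathcal L^{-1}\mathsf P(F+R(Y,F))$ is a contraction of the ball of radius $2\epsilon/\eta$ in the range of $\mathsf P$. At its fixed point, $F'=(1-\mathsf P)(F+R)$. ∎

When $D=D(x)$, the operator $\mathcal L$ multiplies $\hat Y_{ab}(k)$ by $1-e(k\alpha-x_a+x_b)$.

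### 2.4 Computing modulo exponentially small errors

We use a version of Robinson's asymptotic numbers. Fix denominators $q=q_n\to\infty$ and a free ultrafilter on the indices $n$. Limits, $o(\cdot)$ and "large $n$" refer to this ultrafilter, and we usually omit $n$.

A sequence is *moderate* if it is bounded by $e^{o(q)}$. It is *negligible* if it is bounded by $e^{-cq}$ for some $c>0$. Moderate complex sequences modulo negligible ones form a field $\mathbb K$ with a complex conjugation. It is algebraically closed, because a monic polynomial with moderate coefficients has moderate roots.

Given an open strip, let $\mathcal R$ be the ring of sequences of periodic holomorphic functions that are moderate on each closed substrip, modulo those that are negligible in $L^2(\mathbb T)$. By the three lines theorem, the latter are negligible on each closed substrip.

Call an integer sequence $k$ *small* if $k=o(q)$. Then $e_k$ is a unit of $\mathcal R$. Put
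$$\Gamma=\{e(k\alpha):k\text{ small}\}\subset\mathbb K^*.$$
By (2.1), $e(k\alpha)\ne1$ in $\mathbb K$ for small $k\neq0$. We also have:

**(F)** If $f\in\mathcal R$ and $\hat f(k)=0$ in $\mathbb K$ for every small $k$, then $f=0$.

Indeed, $\|f\|_2^2\le\max|\hat f|\cdot\sum|\hat f|$. So the largest coefficient of a nonzero $f$ is not negligible, and analyticity forces its index to be small.

## 3. Almost reducibility

**Theorem 3.1.** *If $A$ is subcritical on $|\operatorname{Im}\theta|<h$, then $A^B=C$ for some $B\in GL_m(\mathcal R)$ and $C\in GL_m(\mathbb K)$. The eigenvalues of $C$ have modulus one, and distinct eigenvalues are distinct modulo $\Gamma$.*

*If $A$ is $G$-valued, then on a thinner strip $B$ can be chosen with $G$-valued representatives, and $\deg B$ is small.*

Theorem B follows by putting $C$ in Jordan form and passing to a subsequence.

*Proof.* Let $T=T_A$. On each space $L^2(\mathbb T+iy)^m$ with $|y|<h$, its spectrum lies on the unit circle.

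**Step 1: an approximate Cayley–Hamilton identity.** Let $P$ project onto the Fourier modes $|k|\le2q$. Its rank is $\nu=m(4q+1)$. On its range put
$$\chi(z)=\det(z-PTP),\qquad \Phi(z)=\operatorname{adj}(z-PTP).$$
Fix $R>1$ and $|y|<h$. We claim that, with the operator norm of $L^2(\mathbb T+iy)^m$,
$$|\chi(z)|+\|\Phi(z)\|\le R^\nu e^{o(q)}\qquad(|z|=R).\tag{3.1}$$

The operator $X=z-T\in M_m(\mathcal A)$ satisfies $|X|\ge c$ for some $c\in(0,1]$. If $s_i$ are the singular values of $PXP$, both terms in (3.1) are at most $c^{-1}\prod_i\max(s_i,c)$.

Let $\tau$ also denote the normalized trace of $M_m(\mathcal A)$. Every $Y\in M_m(\mathcal A)$ satisfies $\|[P,Y]\|_{HS}^2=o(\nu)$ and $\nu^{-1}\operatorname{tr}PYP\to\tau(Y)$, as one checks on monomials. Comparing moments, the distribution of the $s_i$ converges to that of $|X|$, uniformly in $z$. Therefore
$$\frac1\nu\sum_i\log\max(s_i,c)\to\tau(\log|X|)=\log R+\operatorname{Re}\tau\big(\log(1-T/z)\big)=\log R.$$
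The first equality follows by differentiating along $1-sT/z$, $0\le s\le1$. The second holds because $\tau(T^j)=0$ for $j\ge1$. This proves (3.1). Letting $R\to1$ shows that $\chi$ is moderate on the unit circle.

Let $\mathsf v\in\mathbb C^m$ be a unit vector and $f=e_j\mathsf v$ with $0\le j<q$. Then $(z-T)\Phi(z)f=\chi(z)f-(1-P)T\Phi(z)f$, so
$$\chi(T)f=\frac1{2\pi i}\oint_{|z|=R}(z-T)^{-1}(1-P)T\Phi(z)f\,dz.$$
Applying (3.1) at the heights $\pm y$, with $y>0$, gives
$$\|(1-P)T\Phi(z)f\|_{L^2(\mathbb T)}\le e^{-4\pi yq}\,R^\nu e^{o(q)}\,e^{2\pi yq}.$$
This is negligible if $R$ is close to $1$. Put $\chi_j(z)=\chi(e(-j\alpha)z)$. By (2.2),
$$\|\chi_j(T)\mathsf v\|_{L^2(\mathbb T)}\le e^{-cq}\qquad(0\le j<q).\tag{3.2}$$

**Step 2: a combination of the $\chi_j$ with bounded clusters of zeros.** Choose $\varepsilon\to0$, with $\varepsilon\ge1/q$, so slowly that $\|(z-T)^{-1}\|_{L^2(\mathbb T)}\le q$ whenever $||z|-1|\ge\varepsilon$. Put $\Omega=\{||z|-1|\le2\varepsilon\}$ and $M=5m+1$, so that $Mq>\nu$.

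We interpolate along an orbit, as in [Ji]. For $z\in\Omega$ let $z_j=e(-j\alpha)z$, $0\le j<q$. Equidistribution, the separation (2.1) and $\int\log|1-e(x)|\,dx=0$ give
$$\prod_{i\ne j}|z_i-z_j|\ge e^{-o(q)}$$
uniformly. Since $\chi$ is monic, for $r\le q^{-2}$ we have
$$1=\frac1{2\pi i}\sum_j\oint_{|\zeta-z_j|=r}\frac{\zeta^{Mq-1-\nu}\chi(\zeta)}{\prod_i(\zeta-z_i)^M}\,d\zeta.$$
Hence $\max_j\max_{|\zeta-z|=r}|\chi_j(\zeta)|\ge r^Me^{-o(q)}$, where $o(q)$ does not depend on $z$ or $r$.

Fix a non-negligible $r\le q^{-10}$ so small that this lower bound is at least $r^{M+1}$, and that $\sum_j|\chi_j|\le1/r$ on $|z|\le1+4\varepsilon$.

Let $g=\sum c_j\chi_j$, with the $c_j$ independent and uniform in the unit disc. At a point where some $|\chi_j|\ge r^{M+1}$, the probability that $|g|<r^{M+3}$ is at most $r^4$. Since $\Omega$ has an $r$-net of $O(r^{-2})$ points, we can choose $g$ so that every $z\in\Omega$ lies within $2r$ of a point $\zeta$ with $|g(\zeta)|\ge r^{M+3}$.

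Jensen's formula on the disc of radius $1/q$ about $\zeta$ shows that $g$ has at most $M_1=3(M+4)$ zeros within $\sqrt r$ of $z$. If $z$ is at distance at least $r$ from all zeros, then factoring $g$ gives
$$|g(\zeta)/g(z)|\le3^{M_1}(1+2\sqrt r)^\nu=O(1).$$
So $1/g$ is uniformly moderate at such points $z$.

**Step 3: generalized eigenvectors.** Choose an annulus $\Omega'$ with $\{||z|-1|\le\varepsilon\}\subset\Omega'\subset\Omega$ whose boundary misses the closed $r$-discs about the zeros of $g$. Let $\Delta$ run over the components of the union of these discs that lie in $\Omega'$. Each has diameter at most $2\nu r<\sqrt r$, so it contains at most $M_1$ zeros. Put
$$\Psi(z)=\frac{g(z)-g(T)}{z-T}\,\mathsf v,\qquad f_\Delta=\frac1{2\pi i}\int_{\partial\Delta}\frac{\Psi(z)}{g(z)}\,dz.$$
The difference quotient is a polynomial in $z$ and $T$ of degree $O(q)$ with moderate coefficients. So the $f_\Delta$ are uniformly moderate on each substrip.

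By (3.2), $g(T)\mathsf v$ is negligible. Hence $\Psi/g-(z-T)^{-1}\mathsf v$ is negligible on $\partial\Omega'$, and $\sum_\Delta f_\Delta-\mathsf v$ is negligible.

Let $\pi_\Delta$ be the monic polynomial whose zeros are those of $g$ in $\Delta$. Since $\pi_\Delta\Psi/g$ is holomorphic on $\Delta$,
$$\pi_\Delta(T)f_\Delta=\frac1{2\pi i}\int_{\partial\Delta}\frac{\pi_\Delta(z)-\pi_\Delta(T)}{z-T}\,\frac{g(T)\mathsf v}{g(z)}\,dz,$$
which is negligible. Thus, for any choice $\Delta=\Delta_n$, the element $f_\Delta\in\mathcal R^m$ is a finite sum of generalized eigenvectors of $T$ over $\mathbb K$.

Now let $\xi$ be a nonzero row vector over $\mathcal R$. Then $\xi\mathsf v\ne0$ for some basis vector $\mathsf v$. There are at most $\nu$ components, so $\xi f_\Delta\neq0$ for some choice of $\Delta_n$. We conclude that no nonzero row vector annihilates all generalized eigenvectors.

**Step 4: the conjugacy.** Choose a set $\Lambda$ of representatives of $\mathbb K^*/\Gamma$. Let $\mathcal W\subset\mathcal R^m$ be the $\mathbb K$-span of the generalized eigenvectors with eigenvalues in $\Lambda$. By (2.2) and Step 3, no nonzero row vector annihilates $\mathcal W$.

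Apply the same argument to the inverse transpose of $A$, with eigenvalues in $\Lambda^{-1}$. This gives a space $\mathcal W'$ of row vectors that annihilates no nonzero element of $\mathcal R^m$.

For generalized eigenvectors $\xi\in\mathcal W'$ and $f\in\mathcal W$, the function $\xi f$ is a generalized eigenvector of $U^{-1}$. Its eigenvalue is $1$ or lies outside $\Gamma$. By (F), $\xi f$ is constant. So we have a nondegenerate pairing $\mathcal W'\times\mathcal W\to\mathbb K$.

Take $l$ independent elements of $\mathcal W$ as the columns of $B$. There is a matrix $B'$ with rows in $\mathcal W'$ and $B'B=I_l$, so $l\le m$. Now take a basis of $\mathcal W$. The rows of $B'$ then span $\mathcal W'$, and $B'(I-BB')=0$ forces $BB'=I$. Thus $B\in GL_m(\mathcal R)$, and $A^B$ is the matrix $C$ of $T|_{\mathcal W}$.

For any $\vartheta>0$ in $\mathbb K$, put $C$ in Jordan form with superdiagonal entries $0$ or $\vartheta$. Then $T$ is similar to an operator within $2\vartheta$ of a normal operator whose spectrum is the union of the circles $|z|=|\lambda_i|$. Each component of the closed $2\vartheta$-neighborhood of these circles must meet the spectrum of $T$. So $||\lambda_i|-1|\le4m\vartheta$. As $\vartheta$ is arbitrary, $|\lambda_i|=1$ in $\mathbb K$.

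**Step 5: the group $G$.** Put $B^\dagger(\theta)=B(\bar\theta)^*$. The matrix $W=B^\dagger JB$ satisfies $C^*W^+C=W$. By (F) and the properties of the eigenvalues, $W$ is constant. Replacing $B$ by $BB(0)^{-1}$ gives $W=J$. The representatives $B(JB^\dagger JB)^{-1/2}$ are then exactly $G$-valued.

Finally, $\det B_{11}$ and $\det B_{22}$ are moderate on a strip and have modulus at least $1$ on $\mathbb T$. So they are within $1/2$ of trigonometric polynomials of degree $o(q)$, and $\deg B$ is small. ∎

## 4. Opening gaps in a transversal family

Let $A_t$ be a family of $G$-valued cocycles, holomorphic on a fixed strip and analytic in $t$ near $0\in\mathbb R^N$. Consider two conditions, each required for every choice of denominators, ultrafilter and thin strip in §2.4.

* **(T) Transversality.** If $X\in M_{2p}(\mathcal R)$ satisfies $X^+A_0=A_0X$ and $\int_{\mathbb T}\operatorname{tr}(XA_0^{-1}\partial_{t_i}A_t|_{t=0})=0$ for all $i$, then $X=0$.
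* **(S) Simplicity.** For every sequence of parameters $t=(t_n)$, each eigenspace of $T_{A_t}$ on $\mathcal R^{2p}$ with eigenvalue of modulus one has $\mathbb K$-dimension at most one.

Both conditions are preserved by conjugacies analytic in $t$. For (T), such a conjugacy adds terms $Y-A_0^{-1}Y^+A_0$ to $A_0^{-1}\partial A$, and these pair to zero with an invariant $X$. Both conditions also pass to direct summands, by extending by zero.

**Theorem 4.1.** *Suppose $A_0$ is subcritical, $\deg A_0=0$ and $\rho(A_0)\in\alpha\mathbb Z$. Assume (T), and if $p\ge2$ assume (S). Then there are arbitrarily small $t$ such that $A_t$ is UH and $\rho(A_t)=\rho(A_0)$.*

We first treat a family whose eigenvalues move independently. The iteration is in the spirit of [AFK, HY]. Creating gaps from resonances of opposite type goes back to [MP, Pu, GS].

**Proposition 4.2.** *Let $p\ge2$ and $h>0$, and let $r$ be small in terms of $p$ and $h$. Let*
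$$A_u=D(x^0+u)e^{F_u},\qquad u\in[-r,r]^{2p},\qquad |F_u|_h\le r^{12(p+1)},$$
*where $F_u\in\mathfrak g_h$ is continuous in $u$. Assume (S). If $\rho_*\in\mathbb Z+\alpha\mathbb Z$ and $|\rho_*-\sigma(x^0)|\le r^2$, then some $A_u$ is UH with rotation number $\rho_*$.*

*Proof.* Set
$$\gamma_j=r^{(p+1)2^j},\qquad \epsilon_j=\gamma_j^{12},\qquad \eta_j=\gamma_j^4,\qquad h_j=\tfrac h2(1+2^{-j}),\qquad \delta_j=h_j-h_{j+1}.$$
Let $Q_j$ be the least denominator exceeding $\gamma_j^{-2}$, and put $K_j=\gamma_jQ_j$. Then $K_j\ge Q_j^{1/2}\ge1/\gamma_j$. For small $r$ we have $\delta_j\ge\gamma_j^{1/2}$, so $\delta_jK_j\ge Q_j^{1/4}$ and
$$e^{-\delta_jK_j}\le Q_j^{-12}\le\epsilon_{j+1}.\tag{4.1}$$

Let $\mathcal B_j\subset\mathbb T$ be the $2\eta_j$-neighborhood of $\{k\alpha:|k|\le K_j\}$. Group these $k$ by their residue modulo the preceding denominator $Q_j^-\le\gamma_j^{-2}$. By (2.1), each class contributes a subset of an interval of length $2K_j/(Q_j^-Q_j)+4\eta_j$. Thus $\mathcal B_j$ is covered by at most $3K_j$ intervals of total length at most $3\gamma_j$.

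For each large $n$ we now make a finite construction. Put $Q=Q_n$ and $\mathcal B=\bigcup_{j\le n}\mathcal B_j$.

**Step 1: the target eigenvalues.** We find $x\in\mathbb R^{2p}$ with $|x-x^0|_\infty\le r/2$, and integers $k_1,\dots,k_p=o(Q)$, such that:

* (a) $\sigma(x)=\rho_*$ and $x_i-x_{p+i}\equiv k_i\alpha\pmod1$;
* (b) $x_a-x_b\notin\mathcal B$ for $a\ne b$;
* (c) $\|x_a-x_b-k\alpha\|_{\mathbb T}\ge2Q^{-2}$ for $|k|\le Q/2$, except for the *resonant* triples $(a,b,k)=(a,a,0)$, $(i,p+i,k_i)$, $(p+i,i,-k_i)$.

Fix $\kappa\in(0,1/4)$ and let $I$ be any integer translate of $\mathbb Z\cap[-\kappa Q,\kappa Q]$. By (2.1), at most $3K_j+6\gamma_jQ\le9\gamma_jQ$ of the points $k\alpha$, $k\in I$, lie in $\mathcal B_j$. Use this bound for $j>j_0$ and equidistribution for $j\le j_0$, and then let $j_0\to\infty$. The proportion of these points lying in $\mathcal B$ is at most $6\gamma_0+o(1)$, uniformly in $I$.

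Write $\rho_*\equiv k_*\alpha$. Choose $k_1,\dots,k_{p-1}$ independently and uniformly in $[-\kappa Q,\kappa Q]$, and put $k_p=k_*-\sum_{i<p}k_i$. Since $p\ge2$, the preceding estimate applies to $k_p$ as well, after conditioning on $k_2,\dots,k_{p-1}$. So the probability that some $k_i\alpha$ lies in $\mathcal B$ is at most $6p\gamma_0+o(1)$.

With probability $(r/4p)^{p-1}+o(1)$, which is larger, each $k_i\alpha$ with $i<p$ has a real lift $y_i$ within $r/(8p)$ of $x_i^0-x_{p+i}^0$. Choose such $k_i$ with no $k_i\alpha$ in $\mathcal B$. The lift $y_p=\rho_*-\sum_{i<p}y_i$ of $k_p\alpha$ is within $r/4$ of $x^0_p-x^0_{2p}$. This works for every $\kappa$ and all sufficiently large $n$, so we can arrange $k_i=o(Q)$.

Next choose the $x_{p+i}$ independently and uniformly within $r/4$ of $x^0_{p+i}$, and put $x_i=x_{p+i}+y_i$. This gives (a). For indices in the same pair, (b) holds by construction and (c) holds by (2.1).

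For indices in different pairs, $x_a-x_b$ has density at most $2/r$ and must avoid a set of measure at most $6\gamma_0+O(1/Q)$. So (b) and (c) hold with positive probability.

**Step 2: iteration.** Put $\xi_0(u)=x^0+u-x$. We construct continuous maps $\xi_j$ on the whole cube with $|\xi_{j+1}-\xi_j|_\infty\le\epsilon_j$. On the closed set
$$\mathcal K_j=\{u:|\xi_i(u)|_\infty\le2\epsilon_i\text{ for all }i<j\},$$
the cocycle $A_u$ will be conjugate, continuously in $u$, to $D(x+\xi_j)e^{F_j}$ with $|F_j|_{h_j}\le\epsilon_j$.

Let $j\le n$ and $u\in\mathcal K_{j+1}$. By (b), Lemma 2.1 with $\eta=\eta_j$ removes all off-diagonal modes with $|k|\le K_j$. This leaves $F'=F^{\rm d}+F^{\rm tail}$, where $F^{\rm d}$ is diagonal of degree at most $K_j$ and
$$|F^{\rm tail}|_{h_{j+1}}\le2\epsilon_je^{-2\pi\delta_jK_j}.$$
Solve $\psi^+-\psi=F^{\rm d}-\hat F^{\rm d}(0)$. By (2.1), $|\psi|_{h_j}\le\epsilon_jQ_j=\gamma_j^{11}K_j$.

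Conjugating by $e^\psi$ gives $D(x+\xi_{j+1})e^{F_{j+1}}$, where
$$\xi_{j+1}=\xi_j+\hat F^{\rm d}(0)/2\pi i,\qquad e^{F_{j+1}}=e^{-\psi}e^{-F^{\rm d}}e^{F'}e^\psi.$$
By (4.1),
$$|F_{j+1}|_{h_{j+1}}\le C\epsilon_j\exp\big((2\gamma_j^{11}-2\pi\delta_j)K_j\big)\le Q_j^{-12}\le\epsilon_{j+1}.$$
Extend $\xi_{j+1}-\xi_j$ to the cube with the same bound, by Tietze's theorem.

For the last step, replace $\epsilon_{n+1}$ by the smaller number $Q^{-12}$, which still bounds $F_{n+1}$. On $\mathcal K_{n+2}$, use (c) and Lemma 2.1 with $\eta=Q^{-2}$ to remove all non-resonant terms with $|k|\le Q/2$. The higher modes are $O(e^{-cQ})$ on the strip of width $h/4$.

The resonant terms span an algebra, so the result can be written as
$$D(x)\exp\big(2\pi i\operatorname{diag}\xi_{n+2}+W\big)+O(e^{-cQ}),\qquad |\xi_{n+2}-\xi_{n+1}|_\infty\le\epsilon_{n+1}.$$
The only nonzero entries of $W$ are $W_{i,p+i}=\beta_ie_{k_i}$ and $W_{p+i,i}=\bar\beta_ie_{-k_i}$. Extend $\xi_{n+2}$ as before.

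**Step 3: the parameter.** Since $|\xi_{n+2}-\xi_0|_\infty\le2\epsilon_0<r/2$, the map $u\mapsto u-\xi_{n+2}(u)$ sends the cube into itself. Brouwer's theorem gives $u_n$ with $\xi_{n+2}(u_n)=0$. Then $|\xi_j(u_n)|_\infty\le\sum_{i=j}^{n+1}\epsilon_i\le2\epsilon_j$ for each $j$, so $u_n\in\mathcal K_{n+2}$.

Thus $A_{u_n}$ is conjugate to $D(x)e^W+O(e^{-cQ})$. The conjugacy has degree zero. It and its inverse are bounded by $C\exp\sum_{j\le n}\epsilon_jQ_j=e^{o(Q)}$.

Apply §2.4 with the denominators $Q_n$, and conjugate further by $\operatorname{diag}(e_{k_1},\dots,e_{k_p},1,\dots,1)$. Over $\mathcal R$ we obtain the constant
$$\bigoplus_{i=1}^p e(x_{p+i})\exp\begin{pmatrix}0&\beta_i\\ \bar\beta_i&0\end{pmatrix}.$$
By (S), no $\beta_i$ is negligible. This matrix is normal, with eigenvalues of modulus $e^{\pm|\beta_i|}$. By Mather's criterion, its negligible perturbations are UH.

Hence for large $n$ the cocycle $A_{u_n}$ is UH, and by (R3) it has the rotation number of $D(x)e^W$. The cocycles $D(x)e^{sW}$, $0<s\le1$, are all UH. By (R3) and continuity, this rotation number is $\sigma(x)=\rho_*$. ∎

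*Proof of Theorem 4.1.* Take $B$ and $C$ from Theorem 3.1 for $A_0$.

**Step 1: every infinitesimal deformation is realized.** Put $P_i=B^{-1}A_0^{-1}(\partial_{t_i}A_t|_0)B$ and $\mathcal LY=Y-C^{-1}Y^+C$. We claim that
$$M_{2p}(\mathcal R)=\mathcal L\big(M_{2p}(\mathcal R)\big)+\sum_i\mathbb KP_i.\tag{4.2}$$

On the $k$-th Fourier mode, $\mathcal L$ has eigenvalues $1-e(k\alpha)\lambda/\lambda'$, where $\lambda,\lambda'$ are eigenvalues of $C$. For each pair, (2.1) allows at most one $k$ with $|k|<q/2$ for which this number has modulus below $1/(2q)$. If that $k$ is small and nonzero, the number is not negligible, by Theorem 3.1.

So for some $\delta>0$, the inverse of $\mathcal L$ is uniformly moderate on the modes $0<|k|\le\delta q$. The modes $|k|>\delta q$ of an element of $\mathcal R$ are negligible. Hence every matrix of mean zero lies in the range of $\mathcal L$.

If (4.2) failed, there would be a nonzero $X\in M_{2p}(\mathbb K)$ commuting with $C$ and satisfying $\operatorname{tr}(X\hat P_i(0))=0$ for all $i$. Then $BXB^{-1}$ would contradict (T).

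Averaging with the involution $Y\mapsto-JY^\dagger J$ gives the real form of (4.2): a $\mathfrak g$-valued matrix is obtained with $\mathfrak g$-valued $Y$ and real coefficients.

**Step 2: a normal form for $C$.** Let $\mathcal V\subset\mathbb K^{2p}$ be a maximal $C$-invariant isotropic subspace. Put $l=\dim\mathcal V$ and $p'=p-l$.

The map induced on $\mathcal V^\perp/\mathcal V$ has no isotropic eigenvector. Splitting off eigenvectors one at a time, we find a $J$-orthonormal basis in which it equals $D(x^0)$, with $x^0$ real. Eigenvectors of opposite sign have different eigenvalues, since otherwise their sum would be an isotropic eigenvector.

Choose a basis $\mathsf v_1,\dots,\mathsf v_l$ of $\mathcal V$ that triangularizes $C$. Follow it by lifts of the orthonormal basis, and then by dual isotropic vectors $\mathsf v'_l,\dots,\mathsf v'_1$ orthogonal to those lifts. After a constant conjugation in $G$, this basis is independent of $n$. In it, $C$ is upper triangular with diagonal middle block. Its diagonal is
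$$D=\operatorname{diag}\big(\lambda_1,\dots,\lambda_l,\,D(x^0),\,\lambda_l,\dots,\lambda_1\big).$$
For $(s,u)\in\mathbb R\times\mathbb R^{2p'}$ put $E(s,u)=\operatorname{diag}(e^sI_l,\,D(u),\,e^{-s}I_l)\in G$.

**Step 3: realizing $E(s,u)C$.** Let $a=12p+13$ and $M=(2p+1)(a+1)$. Using (4.2) degree by degree, we find polynomials $t(s,u)$ and $Y(s,u)$ without constant term such that
$$(A_{t(s,u)})^{Be^{Y(s,u)}}\quad\text{and}\quad E(s,u)C$$
have the same Taylor coefficients over $\mathcal R$ up to order $M$. Indeed, adding homogeneous terms $t'$ and $Y'$ changes the logarithm of the discrepancy, in that degree, by $\mathcal LY'+\sum t_i'P_i$.

Choose representatives with $t$ real and $Y$ $\mathfrak g$-valued, and fix a thinner strip, of width $h$. Both sides are holomorphic in $(s,u)$ and moderate on a ball of non-negligible radius. Put $r=e^{-\delta q}$ with $\delta>0$ small enough. For $|s|,|u|_\infty\le r$, the two sides differ by at most $e^{-cq}+r^{M+1}e^{o(q)}\le r^M$. Also $t(s,u)\to0$ uniformly there.

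Put $\vartheta=r^{a+1}$ and conjugate by
$$\operatorname{diag}(\vartheta^{-l},\dots,\vartheta^{-1},I_{2p'},\vartheta,\dots,\vartheta^l)\in G.$$
This multiplies the off-diagonal entries of $E(s,u)C$ by at most $\vartheta$, and the error by at most $\vartheta^{-2p}$. So for large $n$, the cocycle $A_{t(s,u)}$ is conjugate to
$$\hat A_{s,u}=E(s,u)De^{F_{s,u}},\qquad |F_{s,u}|_h\le r^a,$$
by a conjugacy of degree $\deg B$.

By (R1), it remains to find a UH cocycle $\hat A_{s,u}$ with rotation number
$$\rho_*=\rho(\hat A_{0,0})=\rho(A_0)-\alpha\deg B.$$
Here $\rho_*\equiv k_*\alpha$ with $k_*$ small, and by (R2)
$$\|k_*\alpha-\sigma(x^0)\|_{\mathbb T}=O(r^a).\tag{4.3}$$

**Step 4: conclusion.** Take $s=r$. Lemma 2.1 with $\eta=r/2$ removes the entries that couple the middle block to the others. This conjugates $\hat A_{r,u}$ to $A^{\rm hyp}_u\oplus A'_u$, where
$$A'_u=D(x^0+u)e^{F_u},\qquad |F_u|_h\le2r^a.$$
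The summand $A^{\rm hyp}_u$ is within $O(r^a)$ of the constant $\operatorname{diag}(e^r\lambda_i,e^{-r}\lambda_i)$. So it is UH with rotation number zero. There are three cases.

* If $p'=0$, then (4.3) and (2.1) give $k_*=0$, and we are done.
* If $p'=1$, then (4.3) says that $e(x_1^0)/e(x_2^0)\in\Gamma$. These eigenvalues are distinct by Step 2, which contradicts Theorem 3.1.
* If $p'\ge2$, fix one large $n$. The family $A'_u$ inherits (S), because the conjugacies are now bounded on a fixed strip, uniformly in $u$. Apply Proposition 4.2. ∎

## 5. Non-critical trigonometric polynomials

Let $w$ be a real trigonometric polynomial of exact degree $d\ge1$; it will play the role of $E-v$. Put
$$S_w=\begin{pmatrix}w&-1\\1&0\end{pmatrix},\qquad \mathcal J=\operatorname{span}_{\mathbb C}\{V^kU^j:|k|\le d,\ |j|\le1\}\subset\mathcal A.$$
For small $t=t^*\in\mathcal J$ let
$$H_t=U+U^{-1}-w+t,\qquad N(t)=\tau\big(1_{(-\infty,0)}(H_t)\big).$$

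**Proposition 5.1.** *Suppose $S_w$ is subcritical or has positive Lyapunov exponent, and $N(0)\in\mathbb Z+\alpha\mathbb Z$. Then there are arbitrarily small $t$ such that $H_t$ is invertible and $N(t)\equiv N(0)\pmod 1$.*

We use two families of representations of $\mathcal A$ on $\ell^2(\mathbb Z)$.

* In the *direct* picture, $U$ is the shift $u_n\mapsto u_{n+1}$ and $V$ is multiplication by $e(\theta+n\alpha)$.
* In the *dual* picture, $V^{-1}$ is the shift and $U$ is multiplication by $e(\theta+n\alpha)$.

In either picture,
$$(H_tu)_n=\sum_{|j|\le b}c_j(\theta+n\alpha)u_{n+j},$$
with $b=1$ or $b=d$ respectively. The coefficients $c_{\pm b}$ are nonzero constants at $t=0$.

Let $A_t(\theta)$ be the companion cocycle. For solutions of $H_tu=0$ it sends $(u_{-b},\dots,u_{b-1})$ to $(u_{-b+1},\dots,u_b)$. Gaussian elimination shows that, for $z\ne0$,
$$z-T_{A_t}\text{ is invertible}\iff\sum_jc_jz^jU^j\text{ is invertible on }L^2(\mathbb T).\tag{5.1}$$
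In particular, $A_t$ is UH exactly when $H_t$ is invertible.

Write $u'=(u_0,\dots,u_{b-1})$ and $u''=(u_{-b},\dots,u_{-1})$. Let $\Xi$ be the block of $H_t$ with rows $[0,b)$ and columns $[-b,0)$. It is triangular and invertible. Self-adjointness implies that the current $\operatorname{Im}\langle u',\Xi u''\rangle$ is conserved along solutions. So in the coordinates $\xi_\pm=u'\pm i\Xi u''$, the cocycle $A_t$ takes values in $U(b,b)$.

**Lemma 5.2.** *We have $\deg A_t=0$ and $\rho(A_t)=c-N(t)$, where $c\in\alpha\mathbb Z$ is constant.*

*Proof.* This is Sturm oscillation theory. Consider $H_t-E$ as $E$ increases from a very negative $E_0$ to $0$. At $E_0$ the cocycle is UH. By (R3) it has degree zero and rotation number $c\in\alpha\mathbb Z$.

Let $g$ be the $k$-th iterate, with $k\ge2b$, and let $H'$ be the restriction of $H_t$ to $[0,k)$. Impose $\xi_-=0$ at $0$ and $\xi_+=0$ at $k$. This turns $H'$ into $H'-i\Pi$, where $\Pi\ge0$ has rank $2b$. By elimination, $\det g_{11}$ is a nonzero $E$-independent multiple of $\det(H'-i\Pi-E)$. Likewise $\det g_{22}$ is such a multiple of $\det(H'+i\Pi-E)$.

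For $\operatorname{Im}E>0$,
$$\frac{\det(H'-i\Pi-E)}{\det(H'-E)}=\det\big(1-i\Pi^{1/2}(H'-E)^{-1}\Pi^{1/2}\big).$$
This is the determinant of a $2b\times2b$ matrix with positive real part, so its argument is bounded by $b\pi$. Hence, as $E$ runs from $E_0$ to $0$, $\tilde\phi(g)$ decreases by the number of negative eigenvalues of $H'$, up to $O(b)$. Divide by $k$ and let $k\to\infty$. ∎

**Lemma 5.3.** *Condition (T) holds in both pictures.*

*Proof.* Let $X$ be as in (T), in companion coordinates, and write $H=H_0$. Regard $X(\theta)$ as an endomorphism of the space of solutions of $Hu=0$.

The banded matrix $H$ has an upper triangular and a lower triangular two-sided inverse. Let $\mathsf G_\theta$ be the first minus the second. Then $H\mathsf G=\mathsf GH=0$ and $|\mathsf G(i,j)|\le C^{1+|i-j|}$. Moreover,
$$\mathsf G(i,j)=0\quad(|i-j|<b),\qquad \mathsf G(j-b,j)=1/c_{-b}.$$
So the columns with $0\le j<2b$ form a basis of solutions, with triangular initial data.

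Let $R_\theta$ be obtained by applying $X(\theta)$ to each column of $\mathsf G_\theta$. Then $HR=RH=0$. The invariance of $X$ gives
$$R_{\theta+\alpha}(i,j)-R_\theta(i+1,j+1)=O\big(C^{|i|+|j|}e^{-cq}\big).\tag{5.2}$$

For a polynomial $P\in\mathcal A$ put $\varphi(P)=\int(PR)(0,0)\,d\theta$. Then $\varphi(PH)=0$. For $P=V^kU^j$, (5.2) and a change of variable show that $\varphi(HP)$ differs from $\int(PRH)(0,0)\,d\theta=0$ by $O(C^{|j|+|k|}e^{-cq})$.

Differentiating the companion matrix in the direction $t$ shows that $A_0^{-1}\dot A$ sends a solution $u$ to $(tu)_0\,\mathsf G(\cdot,0)$. Hence $\operatorname{tr}(XA_0^{-1}\dot A)=(tR)(0,0)$. The hypothesis of (T) therefore says that $\varphi$ is negligible on $\mathcal J$.

Write $[k,j]=\varphi(V^kU^j)$ and $\zeta=e(\alpha)$. The two identities for $\varphi$ read
$$[k,j+1]+[k,j-1]-\sum_{|l|\le d}\hat w(l)\zeta^{jl}[k+l,j]=0,\tag{5.3}$$
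$$\zeta^k[k,j+1]+\zeta^{-k}[k,j-1]-\sum_{|l|\le d}\hat w(l)[k+l,j]=O\big(C^{|j|+|k|}e^{-cq}\big).\tag{5.4}$$

Give $[k,j]$ the weight $|k|+d|j|$. Let $m_\nu$ be the maximum of $C^\nu e^{-cq}$ and of the moduli of all entries that have weight at most $\nu$ or come from $\mathcal J$. Then $m_d$ is negligible. We claim that
$$m_\nu\le C'm_{\nu-1}/\|(\nu-d)\alpha\|_{\mathbb T}\qquad(\nu>d).\tag{5.5}$$

If $k,j\neq0$, the relations (5.3) and (5.4) contain just two entries of the top weight $\nu=|k|+d|j|+d$. They are $[k+d\operatorname{sgn}k,\,j]$ and $[k,\,j+\operatorname{sgn}j]$. The determinant of their coefficients has modulus $|\hat w(d)|\,|1-\zeta^{\nu-d}|$. This gives the required bound for every entry outside $\mathcal J$ with both indices nonzero.

For $[k,0]$ with $|k|>d$, use (5.3) at $(k-d\operatorname{sgn}k,0)$. For $[0,j]$ with $|j|\ge2$, use (5.3) at $(0,j-\operatorname{sgn}j)$. In both cases the other entries have lower weight, come from $\mathcal J$, or have just been bounded. This proves (5.5).

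By (2.1), for $\nu<q$,
$$\prod_{l=1}^\nu\|l\alpha\|_{\mathbb T}^{-1}\le(4q)^\nu/\nu!,$$
which is moderate when $\nu$ is small. So $[k,j]=0$ in $\mathbb K$ for all small $k,j$.

Up to unimodular factors, the numbers $[k,j]$ are the Fourier coefficients of the functions $\theta\mapsto R_\theta(i,0)$. By (F) and (5.2), $R(i,j)=0$ in $\mathcal R$ for all fixed $i,j$. Thus $X$ vanishes on a basis of solutions, and $X=0$. ∎

**Lemma 5.4.** *Condition (S) holds in the dual picture.*

*Proof.* This is Puig's Wronskian argument [Pu]. Let $A_tf=\lambda f^+$ with $|\lambda|=1$. The components of $f$ are $\lambda^jg(\cdot+j\alpha)$ for a single $g\in\mathcal R$, and $\sum_jc_j\lambda^jU^jg=0$.

In the dual picture each $c_j$ has degree at most one. So, up to uniformly negligible errors, $\hat g$ solves a Hermitian three-term recurrence. Its coefficients are bounded and its off-diagonal coefficients are close to $1$.

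For two such functions, the modulus of the Wronskian changes by a uniformly negligible amount at each step. It is negligible at the site $q$, by analyticity, and hence at the site $0$. So some nontrivial $\mathbb K$-linear combination $g$ has $\hat g(0)=\hat g(1)=0$. The recurrence gives $|\hat g(k)|\le C^{|k|}e^{-cq}$, and $g=0$ by (F). ∎

The structure in the next lemma was discovered in [GJYZ] and by Ge and Jitomirskaya; see [GJY, §3]. We include a proof.

**Lemma 5.5.** *Suppose $S_w$ has Lyapunov exponent $L>0$. Then on a thin strip the dual family is conjugate in $U(b,b)$, analytically in small $t$, to $A_t^{\rm hyp}\oplus A_t^{\rm c}$. Here $A_t^{\rm hyp}$ is UH, $A_t^{\rm c}$ takes values in some $U(p,p)$, and $A_0^{\rm c}$ is subcritical.*

*Proof.* By the facts (G1) and (G2) recalled in §6, there is $s_0>0$ such that $S_w(\cdot+is)$ is UH with exponent at least $L$ for $0<|s|<s_0$. By unique ergodicity, the growth rates on its two invariant line bundles are uniform.

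By (5.1) in the direct picture, the element
$$e^{-2\pi y}U+e^{2\pi y}U^{-1}-w(\cdot+is)\in\mathcal A$$
is therefore invertible for $0<|s|<s_0$ and $2\pi|y|<L$. Now read (5.1) in the dual picture. It says that $T_{A_0(\cdot+iy)}$ has no spectrum in $0<|\log|z||<2\pi s_0$.

So on the strip $2\pi|y|<L$ there is a dominated splitting $E^s\oplus E^c\oplus E^u$, with subexponential growth on $E^c$ in both time directions. Dominated splittings of holomorphic cocycles are holomorphic [AJS].

On $\mathbb T$, invariance of the form shows that $E^s$ and $E^u$ are isotropic and orthogonal to $E^c$. Hence $E^s\oplus E^u$ and $E^c$ are nondegenerate, and each has equally many positive and negative directions.

Complex vector bundles over $\mathbb T$ are trivial, so both bundles have continuous $J$-orthonormal frames. Approximating, projecting and orthonormalizing gives analytic frames. This splits $A_0$.

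For $D=A_0^{\rm hyp}\oplus A_0^{\rm c}$, the operator $\mathcal L$ of Lemma 2.1 is invertible on the off-diagonal blocks. Indeed, on a thinner strip, a forward or backward Neumann series converges on each block that joins $E^c$ to $E^s$ or $E^u$. Lemma 2.1 then splits $A_t$ for small $t$. ∎

*Proof of Proposition 5.1.* If $S_w$ is subcritical, apply Theorem 4.1 to the direct family, for which $p=1$. Its hypotheses hold by Lemmas 5.2 and 5.3.

If $L>0$, use the dual picture. When the center is trivial, $t=0$ works. Otherwise apply Theorem 4.1 to $A^{\rm c}_t$. Conditions (T) and (S) hold by Lemmas 5.3 and 5.4. By (R1), (R3) and Lemma 5.2, $A_t^{\rm c}$ has degree zero and $\rho(A^{\rm c}_t)+N(t)$ is a constant in $\alpha\mathbb Z$.

In both cases we obtain arbitrarily small $t$ with $A_t$ UH and $N(t)\equiv N(0)$. ∎

## 6. Critical cocycles

For an analytic $SL(2,\mathbb R)$ cocycle $A$, let $L(A,y)$ be the Lyapunov exponent of $A(\cdot+iy)$. We use these results from [Av1].

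* **(G1)** $L$ is continuous in $(A,y)$. In $y$ it is even, convex and piecewise affine, with slopes in $2\pi\mathbb Z$. Its right slope at $0$ is written $2\pi\omega(A)$, and the *acceleration* $\omega$ is upper semicontinuous.
* **(G2)** If $L(A,y)>0$, then $A(\cdot+iy)$ is UH if and only if $L(A,\cdot)$ is affine near $y$. In that case the invariant projections $\Pi^u,\Pi^s$ are holomorphic in the phase. The function $L(\cdot,y)$ is then smooth near $A$, with derivative $\operatorname{Re}\int\operatorname{tr}(\Pi^uA^{-1}\dot A)(x+iy)\,dx$.

The cocycle is *critical* if $L(A,0)=0<\omega(A)$. A non-critical cocycle is subcritical or has positive exponent, and non-criticality is an open condition.

*Proof of Theorem C.* Suppose that a nonempty relatively open subset $\mathcal S$ of a level set of the fibered rotation number consists of critical cocycles. Take $A\in\mathcal S$ with the least acceleration $\omega\ge1$. Choose $y_0>0$ such that $L(A,y)=2\pi\omega y$ on $[0,2y_0]$.

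For $A'\in\mathcal S$ near $A$, the slope of $L(A',\cdot)$ at $y_0$ is $2\pi\omega$, and its right slope at $0$ is at least $2\pi\omega$. Since $L(A',0)=0$, the function $L(\cdot,y_0)$ is constant on $\mathcal S$ near $A$.

Let $\mathsf j$ be the rotation by $\pi/2$, and put $M=(\Pi^u-\Pi^s)\mathsf j$. This matrix is holomorphic for $0<\operatorname{Im}z<2y_0$, and
$$M^{\top}=M,\qquad \det M=-1,\qquad M^+=AMA^{\top}.\tag{6.1}$$
For a real symmetric trigonometric polynomial matrix $S$, put
$$\Lambda(S)=\frac d{ds}\Big|_{s=0}L(Ae^{s\mathsf jS},y_0)=\frac12\operatorname{Re}\int\operatorname{tr}(MS)(x+iy_0)\,dx.$$

**Step 1: $\Lambda$ does not take both signs on positive definite $S$.** Otherwise there are $S_0>0$ and $S_1$ with $\Lambda(S_0)=0\ne\Lambda(S_1)$. Choose $K$ with $S_1+KS_0>0>S_1-KS_0$.

Multiplying $A$ by $e^{\mathsf jS}$ weakly increases the rotation number if $S\ge0$, and weakly decreases it if $S\le0$. So for each small $s>0$ there is $\kappa\in[-K,K]$ with $Ae^{s\mathsf j(S_1+\kappa S_0)}\in\mathcal S$. Constancy of $L(\cdot,y_0)$ gives $s\Lambda(S_1)=O(s^2)$, a contradiction.

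After replacing $M$ by $-M$ if necessary, we have $\operatorname{Re}\int\operatorname{tr}(MS)\ge0$ for all $S\ge0$.

**Step 2: two-sided bounds on $\operatorname{Re}M$.** For a real unit vector $\xi$ write $f=\xi^\top M\xi=\sum f_ke(kz)$. By Step 1 and Herglotz's theorem, the numbers $(f_k+\overline{f_{-k}})/2$ are the Fourier coefficients of a positive measure.

The difference between $\operatorname{Re}f(x+iy)$ and the Poisson integral of this measure is
$$\sum_{k>0}2\sinh(2\pi ky)\operatorname{Re}\big(f_{-k}e(-kx)\big).$$
This is $O(y)$ as $y\downarrow0$, because $|f_{-k}|\le Ce^{-2\pi ky_0}$. Hence the real symmetric matrix $\operatorname{Re}M=(M+M^*)/2$ satisfies $\operatorname{Re}M\ge-Cy$.

By (6.1), $M^{-1}=-\mathsf j^\top M\mathsf j$, so $\operatorname{Re}M^{-1}\le Cy$. Since $\operatorname{Re}M=M^*(\operatorname{Re}M^{-1})M$, we obtain
$$-Cy\le\operatorname{Re}M\le Cy\,M^*M.\tag{6.2}$$

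**Step 3: reflection.** By (6.2), the matrices $(1+M)^{-1}$ and $Z=(1-M)(1+M)^{-1}$ are bounded for small $y$, and
$$1-Z^*Z=4\,(1+M^*)^{-1}(\operatorname{Re}M)(1+M)^{-1}=O(y).$$
So $Z(z)$ above the real axis and $(Z(\bar z)^*)^{-1}$ below it have the same Fourier coefficients. Thus $Z$ extends holomorphically across $\mathbb T$, and $M=2(1+Z)^{-1}-1$ extends meromorphically.

By (6.1), the finite set of real poles of $M$ is invariant under the irrational rotation. It is therefore empty.

Now (6.2) gives $M=iW$ on $\mathbb T$, with $W$ real symmetric and $\det W=1$. So $\pm W$ is positive definite. By (6.1), $(\pm W)^{1/2}$ conjugates $A$ analytically to a cocycle of rotations.

Since $A$ is homotopic to a constant, the angle is a periodic real-analytic function $\psi$. Then $L(A,y)=|\operatorname{Im}\int\psi(x+iy)\,dx|=0$ for small $y$. This contradicts $\omega\ge1$. ∎

## 7. Proof of Theorem A

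We need an analytic version of the projection lemma of [ABD]; compare [Av2].

**Lemma 7.1.** *Let $w$ be a nonconstant real trigonometric polynomial and $h,\epsilon>0$. Every $SL(2,\mathbb R)$ cocycle sufficiently close to $S_w$ in $C_h^\omega$ has the form $(S_{w'})^{e^Y}$, with $w'$ and $Y$ real and $\|w'-w\|_h+\|Y\|_h<\epsilon$.*

*Proof.* By the Lyusternik–Graves theorem, it suffices to show that the derivative of $(w',Y)\mapsto(S_{w'})^{e^Y}$ at $(w,0)$ is onto. After left translation, this derivative is
$$(f,Y)\mapsto f\mathsf n+Y-S_w^{-1}Y^+S_w,\qquad \mathsf n=\begin{pmatrix}0&0\\-1&0\end{pmatrix}.$$
Its range contains $f\mathsf n_k$ for all $f\in C^\omega_h$ and $k\ge0$, where $\mathsf n_k=(S_w^{(k)})^{-1}\mathsf nS_w^{(k)}$.

The kernel of $\mathsf n_k(z)$ is the line of solutions that vanish at the site $k$. If $w(z+(k+1)\alpha)\neq0$, then $\mathsf n_k,\mathsf n_{k+1},\mathsf n_{k+2}$ have distinct kernels at $z$, so they span $\mathfrak{sl}_2(\mathbb C)$. Every complex $z$ admits such a $k$.

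The determinants of these triples are thus Laurent polynomials in $e(z)$ without a common zero. They generate the unit ideal. Cramer's rule, followed by taking real parts on $\mathbb T$, shows that the derivative is onto. ∎

We also use two classical facts about Schrödinger operators and Jacobi matrices with positive off-diagonal entries [Jo, DS]. An energy lies outside the spectrum exactly when the transfer cocycle is UH. The integrated density of states equals $1-2\operatorname{rot}$, where $\operatorname{rot}$ is the fibered rotation number.

*Proof of Theorem A.* An open gap persists, with its label, under uniformly small perturbations. So only density needs proof. Since $C_h^\omega$ embeds continuously and densely in $C^r$, it suffices to treat $C^\omega_h$.

We may start from a nonconstant trigonometric polynomial $v$. Choose $E$ with $N_v(E)=\ell$, and put $w_0=E-v$.

By Theorem C and Lemma 7.1, there is $w_1$ arbitrarily close to $w_0$ such that $S_{w_1}$ is non-critical and $N_{E-w_1}(E)=\ell$.

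Approximate $w_1$ within $\delta$ by a nonconstant trigonometric polynomial. The integrated density of states is continuous and monotone in the potential, so adding a constant of size at most $\delta$ restores the value $\ell$. For small $\delta$ we obtain a trigonometric polynomial $w$ near $w_0$ with $S_w$ non-critical and $N_{E-w}(E)=\ell$.

Proposition 5.1 gives arbitrarily small $t$ with $H_t$ invertible and $N(t)=\ell$. Write
$$H_t=aU+U^{-1}\bar a-\tilde w,$$
where $a\to1$ and $\tilde w\to w$ as $t\to0$, within the trigonometric polynomials of degree at most $d$. For small $t$, the function $\mathsf a=|a|$ on $\mathbb T$ extends to an element of $C^\omega_h$, and it tends to $1$ there.

In the direct picture, a diagonal unitary replaces $a$ by $\mathsf a$. The resulting Jacobi matrix has, at energy zero, the transfer cocycle
$$\begin{pmatrix}\tilde w/\mathsf a&-1/\mathsf a\\ \mathsf a&0\end{pmatrix}\in SL(2,\mathbb R).$$
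This cocycle is UH, has rotation number $(1-\ell)/2$, and tends to $S_w$ in $C^\omega_h$.

By Lemma 7.1 it is conjugate, by a map close to the identity, to $S_{w'}$ with $w'$ close to $w$. Hence $v'=E-w'$ is as close to $v$ as we wish, and $E$ lies in an open gap of $H_{v',\theta}$ with label $\ell$.

There are countably many labels, so Baire's theorem gives the generic statement. The labels are dense in $(0,1)$, so a spectrum with all gaps open contains no interval. It has no isolated points, and is therefore a Cantor set. ∎
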